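\documentclass[a4paper,reqno,oneside,11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{problem}[lemma]{Problem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\acc}{\mathrm{acc}}
\newcommand{\init}{\mathrm{init}}

\title{The time complexity of Weisfeiler--Leman equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \textit{$k$-dimensional Weisfeiler--Leman algorithm} colours the $k$-tuples of vertices of a graph and refines this colouring until it is stable. Two graphs are \textit{$k$-equivalent} if the algorithm does not tell them apart. Immerman and Lander showed that $k$-equivalence of $n$-vertex graphs can be decided in time $O(n^{k+1}\log n)$, and a recent preprint of OpenAI gives a lower bound of $n^{\Omega(k)}$ for large $k$. In this paper we show that time $n^{k-1-o(1)}$ is necessary for every $k\geq 3$. This is unconditional for multitape Turing machines. For random access machines it follows from the Strong Exponential Time Hypothesis, and determines the exponent up to an additive error of one. In the proof we fold a long bootstrap percolation process onto few vertices.
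\end{abstract}

\section{Introduction}

The Weisfeiler--Leman algorithm was introduced in 1968~\cite{WL} as a test for graph isomorphism. Its $k$-dimensional version is a main ingredient of Babai's quasipolynomial isomorphism algorithm~\cite{Babai}, and the equivalence relation it defines has turned up in several other places. It coincides with equivalence in first-order logic with counting and $k+1$ variables~\cite{CFI}, and with having the same number of homomorphisms from every graph of treewidth at most $k$~\cite{Dvorak}.

The algorithm runs as follows. Fix $k\geq 2$, and let $\chi_0(\bar v)$ be the isomorphism type of the ordered $k$-tuple $\bar v$ of vertices. Write $\bar v[i/w]$ for the tuple obtained from $\bar v$ by replacing its $i$th entry with $w$, and let
$$\chi_{t+1}(\bar v)=\Big(\chi_t(\bar v),\ \big\{\!\!\big\{ \big(\chi_t(\bar v[1/w]),\dots,\chi_t(\bar v[k/w])\big) \mid w\in V(G)\big\}\!\!\big\}\Big),$$
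where double braces denote a multiset. Graphs $G$ and $H$ are \textit{$k$-equivalent}, written $G\equiv_k H$, if for every $t$ each colour of $\chi_t$ occurs equally often in $G$ and in $H$. Throughout, $k$ is fixed and the number $n$ of vertices is large. The standard upper bound for testing this relation dates from 1990.

\begin{theorem}[\cite{IL}]\label{thm:IL}
On a random access machine, $k$-equivalence can be decided in time $O(n^{k+1}\log n)$.
\end{theorem}

Much of the work on lower bounds concerns the number of rounds before the colouring stabilizes. F\"urer~\cite{Furer} showed that $\Omega(n)$ rounds can be needed, and Grohe, Lichter, Neuen and Schweitzer~\cite{GLNS} raised this to $\Omega(n^{k/2})$. D\"oring and Neuen~\cite{DN} proved that $O(n^{k-1})$ rounds always suffice. Such results do not exclude that $k$-equivalence can be decided much faster by some other method. Grohe~\cite{Grohe} proved that the problem is complete for polynomial time, and recently the exponent was shown to grow linearly with $k$.

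\begin{theorem}[\cite{OpenAI}]\label{thm:OpenAI}
For every sufficiently large fixed $k$, deciding $k$-equivalence requires deterministic time $n^{\Omega(k)}$, both on multitape Turing machines and on random access machines.
\end{theorem}

This leaves open whether the factor in front of $k$ in Theorem~\ref{thm:IL} can be reduced.

\begin{problem}\label{prob:main}
Is there a constant $\delta>0$ such that, for all large $k$, one can decide $k$-equivalence in time $O(n^{(1-\delta)k})$?
\end{problem}

The Strong Exponential Time Hypothesis (SETH)~\cite{IP} asserts that for every $\delta>0$ there is a $w$ such that no algorithm, randomized or not, decides satisfiability of $w$-CNF formulas with $N$ variables in time $O(2^{(1-\delta)N})$. Our first theorem shows that under SETH the answer to Problem~\ref{prob:main} is negative, and that the optimal exponent lies between $k-1$ and $k+1$.

\begin{theorem}\label{thm:mainSETH}
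Let $k\geq 3$ and $\varepsilon>0$. Unless SETH is false, no random access machine decides $k$-equivalence in time $O(n^{k-1-\varepsilon})$.
\end{theorem}

For Turing machines we obtain the same exponent without any hypothesis.

\begin{theorem}\label{thm:mainTM}
There is an absolute constant $C$ such that the following holds for every $k\geq 3$. No deterministic multitape Turing machine decides $k$-equivalence in time $O\big(n^{k-1}/(\log n)^{Ck}\big)$. Consequently, for every $\varepsilon>0$, no deterministic random access machine decides it in time $O(n^{(k-1)/2-\varepsilon})$.
\end{theorem}

Both theorems hold for uncoloured graphs with $O(n)$ edges, given by their lists of edges. For $k\geq 4$ the bounds with exponent $k-1$ hold for adjacency matrices as well, since these can be written down in time $n^{2+o(1)}$. We do not close the remaining gap of $n^{2+o(1)}$ between Theorems~\ref{thm:IL} and~\ref{thm:mainSETH}, and our unconditional bound for random access machines has only about half of the exponent of Theorem~\ref{thm:IL}. Also, our bounds apply to infinitely many $n$, while Theorem~\ref{thm:OpenAI} is proved for every large $n$.

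Our method has an analogue in graph bootstrap percolation. To make the $K_r$-process run slowly, Balogh, Kronenberg, Pokrovskiy and Szab\'o~\cite{BKPS} take a chain with far more cliques than vertices and fold it onto a small vertex set. They use arithmetic to rule out unplanned overlaps, and a key lemma then shows that the process can do nothing but follow the chain. We also use folding, with the Weisfeiler--Leman algorithm in place of the $K_r$-process. An infection on about $n^{k-1}$ nodes is folded onto $n$ vertices by writing each node as a $k$-tuple. Its steps come in families of translates, like the chains of a fixed slope in~\cite{BKPS}, and a checksum ensures that two infected nodes never overlap in $k-1$ positions. Our Key Lemma says that the algorithm then learns exactly what the infection does. The chain is now allowed to branch and merge, and so it can compute.

We borrow several ideas. The graphs are of the type introduced by Cai, F\"urer and Immerman~\cite{CFI}, built from linear equations as in~\cite{ABD}. The closest earlier construction is that of~\cite{GLNS}, where such graphs are compressed by periodic identifications. One-way gadgets for $k$-equivalence go back to~\cite{Grohe}. Unconditional lower bounds for pebble games were derived from the time hierarchy theorem by Adachi, Iwata and Kasai~\cite{AIK} and by Berkholz~\cite{Berkholz}.

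In the next section we pass from graphs to systems of linear equations, define folded hypergraphs, and prove the Key Lemma. Section~\ref{sec:SETH} contains the main construction and the proof of Theorem~\ref{thm:mainSETH}. Theorem~\ref{thm:mainTM} is proved in Section~\ref{sec:TM}.

\bigskip

\section{Preliminaries}

We write $[k]=\{1,\dots,k\}$, and constants in $O(\cdot)$ may depend on $k$. Random access machines have words of $O(\log n)$ bits, and instructions computable in time polynomial in the word length.

We work with the \textit{bijective game} on two graphs $G,H$ of the same order, played with $k+1$ pairs of pebbles. In each round Spoiler picks up a pair, Duplicator names a bijection $f\colon V(G)\to V(H)$, and Spoiler places the pair on $v$ and $f(v)$ for a vertex $v$ of his choice. Spoiler wins if the pebbled pairs do not form a partial isomorphism, and Duplicator wins if this never happens. By theorems of Cai, F\"urer and Immerman~\cite{CFI} and Hella~\cite{Hella}, $G\equiv_k H$ if and only if Duplicator has a winning strategy.

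\begin{definition}[Parity system]
A {\em parity system} is a finite family of {\em bags}. Each bag $B$ has a non-empty set $\var(B)$ of variables over $\F_2$ and an equation $\sum_{x\in \var(B)}x=\beta(B)$. For a set $P$ of bags, $\var(P)$ is the set of all their variables.
\end{definition}

\begin{definition}[$k$-strategy]
A {\em $k$-strategy} for a parity system is a non-empty family $\cF$ of pairs $(P,\alpha)$, where $P$ is a set of at most $k+1$ bags and $\alpha\colon\var(P)\to\F_2$ satisfies their equations, with two properties. First, $\cF$ is closed under restriction to subsets of $P$. Second, if $(P,\alpha)\in\cF$, $|P|\leq k$ and $B$ is any bag, then $(P\cup\{B\},\alpha')\in\cF$ for some extension $\alpha'$ of $\alpha$.
\end{definition}

The next lemma is a standard variant of the construction in~\cite{CFI}. We include the proof because the exact number of pebbles matters.

\begin{lemma}[From equations to graphs]\label{lem:CFI}
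Let $k\geq 2$. For every parity system with $m$ bags, each with at most $k+2$ variables, there are graphs $G$ and $H$ of equal order, with $O(m)$ vertices and edges, such that $G\equiv_k H$ if and only if the system has a $k$-strategy.
\end{lemma}

\begin{proof}
We first use vertex colours. The graph $H$ has two vertices $(x,0),(x,1)$ of colour $x$ for each variable $x$, and a vertex $(B,\gamma)$ of colour $B$ for each bag $B$ and each solution $\gamma$ of its equation. We join $(B,\gamma)$ to $(x,\gamma(x))$ for all $x\in\var(B)$. The graph $G$ is defined in the same way, with every $\beta(B)$ replaced by $0$.

Let $\cF$ be a $k$-strategy. Assign to each vertex of colour $B$ the bag $B$, and to each vertex of colour $x$ a fixed bag $B(x)$ containing $x$. Duplicator maintains a pair $(P,\alpha)\in\cF$, where $P$ consists of the bags of the pebbled vertices, such that every pebbled vertex of $G$ is matched with its translate by $\alpha$. When a pair of pebbles is picked up she restricts $\alpha$, and for every bag $B$ she chooses an extension $\alpha_B$ to $B$ in $\cF$. She plays the bijection $(B,\gamma)\mapsto(B,\gamma+\alpha_B|_{\var(B)})$, $(x,b)\mapsto(x,b+\alpha_{B(x)}(x))$. Translation by a single assignment preserves equality and adjacency, so she wins.

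Conversely, suppose Duplicator wins. Let $\cF$ consist of those $(P,\alpha)$ for which the position matching $(B,0)$ with $(B,\alpha|_{\var(B)})$, for all $B\in P$, is winning for her. This family is closed under restriction. To extend, let Spoiler place a free pair on $(B,0)$ and its image $(B,\gamma)$ under a winning bijection. If $\gamma$ disagreed with $\alpha$ on a variable $x$ of some $B'\in P$, then Spoiler would win by moving a third pair to $(x,0)$, as no vertex of colour $x$ is adjacent to both images. So $\cF$ is a $k$-strategy.

To remove the colours, number them $2,\dots,\mu$. In both graphs add a path $w_1\dots w_\mu$, join $w_j$ to all vertices of colour $j$, and add a vertex $w_0$ adjacent to $w_1,\dots,w_\mu$. If there are now $\nu$ vertices, attach $\nu$ leaves to $w_1$ and $2\nu$ leaves to $w_0$. Then $w_0$ and $w_1$ are recognized by their degrees, so colour refinement singles out $w_2,\dots,w_\mu$ in turn, and then each colour class. Spoiler wins once a pair of pebbles lies on vertices separated by colour refinement~\cite{IL}. Hence winning bijections for the new graphs preserve the old colours. In the other direction, Duplicator extends her bijections by the identity.
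\end{proof}

Our parity systems will come from hypergraphs whose nodes are $k$-tuples. We refer to the $k$ coordinates as \textit{rows}.

\begin{definition}[Folded hypergraph]\label{def:folded}
Let $Q$ be a finite set of {\em states} and $Z$ a finite vector space over $\F_2$. A {\em node} is a pair $(q,z)\in Q\times Z^k$. A {\em link} $c$ consists of a set $S_c$ of one, two or three states, a bit $\beta_c$, and for each $i\in[k]$ a non-empty set $Y_{c,i}\subseteq Z^{S_c}$, such that
\begin{equation}\label{eq:additive}
\sum_{q\in S_c}y_q \quad\text{takes the same value for all } y\in Y_{c,i}.
\end{equation}
For every $(y^1,\dots,y^k)\in Y_{c,1}\times\dots\times Y_{c,k}$, the link has the {\em edge} $\{(q,(y^1_q,\dots,y^k_q))\mid q\in S_c\}$. A {\em folded hypergraph} $\cH$ is a finite family of links, together with their edges.
\end{definition}

We run the following bootstrap process on $\cH$. Initially no node is infected, and a node becomes infected when it is the only uninfected node of some edge. Thus the process is started by the edges of size one. Let $X=X(\cH)$ be the final set of infected nodes. It is the smallest set that is \textit{closed}, meaning that no edge has exactly one node outside it. We say that $X$ is \textit{consistent} if there is a function $\val\colon X\to\F_2$ such that $\sum_{v\in e}\val(v)=\beta_c$ for every link $c$ and every edge $e\subseteq X$ of $c$.

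A link may have $|Z|^k$ edges while each $Y_{c,i}$ has only $|Z|$ elements. The next definition keeps to the smaller size.

\begin{definition}[$\Sigma(\cH)$]\label{def:Sigma}
The parity system $\Sigma(\cH)$ has a bag $(c,i,y)$ for every link $c$, row $i$ and $y\in Y_{c,i}$. Its equation is
$$\sum_{q\in S_c}h(i,q,y_q)+\sum_{j\neq i}g(c,\{i,j\})=\begin{cases}\beta_c&\text{if } i=1,\\ 0&\text{otherwise,}\end{cases}$$
where the symbols $h(\cdot)$ and $g(\cdot)$ denote variables.
\end{definition}

For a node $v=(q,z)$ we write $h(v)=\sum_{i}h(i,q,z_i)$. A set of bags is a \textit{transversal} if it has exactly one bag in each row, and it is a \textit{column} of $c$ if, in addition, all its bags belong to the link $c$. The columns of $c$ correspond to its edges. Each variable $g(c,\{i,j\})$ occurs twice in a column, so the equations of the column of an edge $e$ add up to
\begin{equation}\label{eq:column}
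\sum_{v\in e}h(v)=\beta_c.
\end{equation}

\begin{lemma}[Key Lemma]\label{lem:key}
Let $k\geq 2$, and let $\cH$ be a folded hypergraph such that
\begin{itemize}
\item[(i)] $|S_c\cap S_{c'}|\leq 1$ for any two distinct links $c,c'$,
\item[(ii)] any two distinct infected nodes with the same state differ in at least two rows.
\end{itemize}
Then $\Sigma(\cH)$ has a $k$-strategy if and only if $X(\cH)$ is consistent.
\end{lemma}

\begin{proof}
Suppose first that $\cF$ is a $k$-strategy. We show, by induction along the process, that for each $v\in X$ the sum $h(v)$ has one and the same value $\val(v)$ under all $(P,\alpha)\in\cF$ for which $\var(P)$ contains its $k$ variables. Let $v$ be infected through the edge $e$ of the link $c$, and take such a pair $(P,\alpha)$. Restrict it to a transversal that still contains the variables of $h(v)$. For $i=1,\dots,k$ in turn, add the bag in row $i$ of the column of $e$ and discard the previous bag of that row. This uses at most $k+1$ bags at a time and never changes the value of $h(v)$. We end at the column of $e$, so by~\eqref{eq:column} the value is $\beta_c+\sum_{v'\in e\setminus\{v\}}\val(v')$, whatever pair we started from. Finally, $\cF$ contains an assignment to every column, so~\eqref{eq:column} shows that $\val$ is a witness of consistency.

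Now suppose that $X$ is consistent, with witness $\val$. Let $U$ be the direct sum of $k$ copies of $\F_2^Q\oplus Z$, one for each row, of a line for each variable $g(c,\{i,j\})$, and of one more line spanned by a vector $\mathbf 1$. We identify states with the basis vectors of $\F_2^Q$. Define a linear map $\pi$ from affine forms in the variables to $U$ as follows. It sends $h(i,q,z)$ to the vector $(q,z)$ in the $i$th copy, each variable $g(c,\{i,j\})$ to the generator of its line, and the constant $1$ to $\mathbf 1$. For a set $P$ of bags, let $U(P)$ be the span of $\mathbf 1$ and $\pi(\var(P))$.

For a bag $B$ put $\lambda(B)=\pi\big(\beta(B)+\sum_{x\in\var(B)}x\big)$. By~\eqref{eq:additive}, \emph{this vector depends only on the link and the row of $B$}. For a link $c$, let $\lambda(c)$ be the sum of these $k$ vectors. For $v\in X$ put $\lambda(v)=\pi(h(v)+\val(v))$. By~\eqref{eq:column} and the choice of $\val$,
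\begin{equation}\label{eq:full}
\sum_{v\in e}\lambda(v)=\lambda(c)\qquad\text{for every edge $e\subseteq X$ of $c$.}
\end{equation}

Let $T=\{(c_i,i,y^i)\mid i\in[k]\}$ be a transversal, and let $S(T)=\bigcap_i S_{c_i}$. Each $q\in S(T)$ gives a node $(q,(y^1_q,\dots,y^k_q))$, which we call a \textit{node of $T$}. Let $D(T)\subseteq U(T)$ be the span of the vectors $\lambda(v)$ for the infected nodes $v$ of $T$, together with $\lambda(c)$ if $T$ is a column of $c$. A vector $u\in D(T)$ has no $g$-coordinates, and it has the same component in $\F_2^Q$ in every row. We regard this component as a set $S(u)\subseteq S(T)$.

\begin{claim}[Vectors of $D(T)$]\label{cl:D}
Let $u\in D(T)$. If $|S(u)|\leq 1$, then $u=0$ or $u=\lambda(v)$ for an infected node $v$ of $T$. If $|S(u)|\geq 2$, then $T$ is a column of the unique link $c$ with $S(u)\subseteq S_c$, and $|S(u+\lambda(c))|\leq 1$.
\end{claim}

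\begin{proof}
The second statement follows from (i) and $|S_c|\leq 3$. The first is clear when $u$ is a sum of vectors $\lambda(v)$, since the nodes of $T$ have distinct states. By~\eqref{eq:full}, this covers all cases except that $T$ is the column of an edge $e\not\subseteq X$ of a link $c$, and $u$ is the sum of $\lambda(c)$ and some vectors $\lambda(v)$. But then $e$ has at least two uninfected nodes, as $X$ is closed, and both of their states lie in $S(u)$.
\end{proof}

For a set $P$ of at most $k+1$ bags, let $E(P)\subseteq U(P)$ be the span of all $\lambda(B)$ with $B\in P$ and all $D(T)$ with $T\subseteq P$ a transversal. We think of $E(P)$ as the equations that are known on $P$. The main point is that an additional bag reveals nothing new about the others.

\begin{claim}[No shortcuts]\label{cl:restrict}
If $|P|\leq k+1$, $B\in P$ and $P'=P\setminus\{B\}$, then $E(P)\cap U(P')=E(P')$.
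\end{claim}

\begin{proof}
Clearly $E(P')\subseteq E(P)\cap U(P')$. Take $w\in E(P)\cap U(P')$, and write it as
$$w=u+\sum_{B'\in R}\lambda(B'),\qquad\text{where } R\subseteq P \text{ and } u\in\sum_{T\subseteq P}D(T).$$
Let $B$ belong to the link $c$ and the row $i$.

We first arrange that $B\notin R$. Suppose $B\in R$. If $P'$ has another bag of $c$ in row $i$, then that bag has the same vector $\lambda$ and can be used instead. Otherwise, for each $j\neq i$ the set $P'$ has a bag of $c$ in row $j$. Indeed, if it had none, then $g(c,\{i,j\})$ would occur in no bag of $P'$, while $w$ would have coefficient $1$ at this coordinate, contradicting $w\in U(P')$. These $k-1$ bags and $B$ form a column $T\subseteq P$. So we can replace $\lambda(B)$ by the sum of $\lambda(c)\in D(T)$ and the vectors of the other $k-1$ bags.

Now $R\subseteq P'$, so $u\in U(P')$, and it suffices to show that $u\in E(P')$. If $P$ contains no transversal then $u=0$. Otherwise $P$ contains one or two transversals. Call them $T_1$ and $T_2$, allowing $T_1=T_2$; they differ in at most one row. Write $u=u_1+u_2$ with $u_1\in D(T_1)$ and $u_2\in D(T_2)$.

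Assume first that $B$ is the only bag of $P$ in row $i$. Then $u\in U(P')$ vanishes in row $i$, so $S(u_1)=S(u_2)$. If this set has at least two elements, then by Claim~\ref{cl:D} both transversals are columns of the same link $c'$, and we may add $\lambda(c')$ to both $u_1$ and $u_2$. Hence we may assume that it has at most one element. By Claim~\ref{cl:D}, either $u_1=u_2=0$, or $u_1=\lambda(v_1)$ and $u_2=\lambda(v_2)$ for infected nodes $v_1$ of $T_1$ and $v_2$ of $T_2$ with the same state. These nodes differ in at most one row, so $v_1=v_2$ by (ii). In both cases $u=0$.

Assume next that $B$ is one of two bags in its row, say $P'=T_1$ and $B\in T_2$. Then $u_2=u+u_1\in U(T_1)$, and we show that $u_2\in D(T_1)$. The component of $u_2$ in row $j$ is a sum of vectors $(q,y_q)$, where $(c_j,j,y)$ is the bag of $T_1$ in that row. The states $q$ in this sum are exactly those of $S(u_2)$. In particular $S(u_2)\subseteq S(T_1)$. If $|S(u_2)|\geq 2$, then by (i) the transversals $T_1$ and $T_2$ are columns of the same link $c'$, and we may add $\lambda(c')\in D(T_1)\cap D(T_2)$ to $u_2$. Hence we may assume that $|S(u_2)|\leq 1$. By Claim~\ref{cl:D}, either $u_2=0$ or $u_2=\lambda(v)$ for an infected node $v$. In the latter case, the description of the rows of $u_2$ shows that $v$ is a node of $T_1$. Thus $u_2\in D(T_1)$, and $u\in D(T_1)\subseteq E(P')$.
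\end{proof}

We can now define the strategy. Let $L(P)$ be the space of affine forms $\varphi$ in the variables $\var(P)$ with $\pi(\varphi)\in E(P)$. Let $\cF$ consist of all $(P,\alpha)$ with $|P|\leq k+1$ such that every form in $L(P)$ vanishes at $\alpha$. Such an $\alpha$ satisfies the equations of $P$. The family is closed under restriction, and it contains the empty assignment because $E(\emptyset)=\{0\}$.

For the extension property, let $(P',\alpha)\in\cF$ with $|P'|\leq k$, and let $P=P'\cup\{B\}$ for a bag $B\notin P'$. By Claim~\ref{cl:restrict}, every form in $L(P)$ that involves only $\var(P')$ lies in $L(P')$, and so vanishes at $\alpha$. Hence there is a linear functional on the affine forms in $\var(P)$ that is zero on $L(P)$ and agrees with evaluation at $\alpha$ on the forms in $\var(P')$. It sends the constant $1$ to $1$, so it is evaluation at an assignment $\alpha'$ extending $\alpha$, and $(P,\alpha')\in\cF$.
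\end{proof}

\bigskip

\section{Proof of Theorem~\ref{thm:mainSETH} (Random Access Machines).}\label{sec:SETH}

Both theorems rest on a single reduction, which starts from the following model of computation. A \textit{subcube} of $\F_2^M$ is a set obtained by fixing some of the coordinates.

\begin{definition}[Program]\label{def:program}
A {\em program} $\Pi$ on $M$ bits has a finite set of states, including two distinct states $\init$ and $\acc$, and a finite set of {\em rules}. A rule is a tuple $\rho=(q,A,q_1,\delta_1,q_2,\delta_2)$, where $q,q_1,q_2$ are states with $q_1,q_2\neq\init$, the set $A\subseteq\F_2^M$ is a subcube, and $\delta_1,\delta_2\in\F_2^M$. The {\em true} pairs form the smallest set that contains $(\acc,0)$ and, for every rule, contains $(q,x)$ whenever $x\in A$ and it contains both $(q_1,x+\delta_1)$ and $(q_2,x+\delta_2)$. The program {\em accepts} if $(\init,0)$ is true. We write $|\Pi|$ for the number of states and rules.
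\end{definition}

\paragraph{{\bf Remark.}} Programs describe alternating computations~\cite{CKS}. Consider a procedure with a read-only input of length $M^{O(1)}$, a \textit{register} of $M$ bits that is initially zero, and $O(\log M)$ further bits of memory. In one step it may read or flip a bit of the register, make a guess, or split into two branches that must both accept. Let it clear the register before accepting. For a given input, we take as states the possible contents of everything except the register, add a new state $\init$, and write one rule for each possible step. This produces, in time $M^{O(1)}$, a program on $M$ bits that accepts if and only if the procedure does.

\begin{lemma}\label{lem:reduction}
Let $k\geq 3$. From a program $\Pi$ on $M$ bits one can construct graphs $G$ and $H$ of equal order, with $O(|\Pi|\,2^{M/(k-1)})$ vertices, such that $G\equiv_k H$ if and only if $\Pi$ does not accept. The number of edges is linear in the number of vertices, and the construction takes time $2^{M/(k-1)}(M+|\Pi|)^{O(1)}$ on a multitape Turing machine.
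\end{lemma}

We deduce the theorem first.

\begin{proof}[Proof of Theorem~\ref{thm:mainSETH}]
Suppose that $k$-equivalence can be decided in time $O(n^{k-1-\varepsilon})$, where we may assume $\varepsilon\leq 1$. Fix $w$, and consider a $w$-CNF formula with $N$ variables and no repeated clause. The procedure that guesses an assignment in the register and checks the clauses one by one gives a program on $N$ bits of size $N^{O(1)}$. By Lemma~\ref{lem:reduction} we can decide satisfiability in time
$$\big(2^{N/(k-1)}+2^{N(k-1-\varepsilon)/(k-1)}\big)N^{O(1)}=2^{(1-\varepsilon/(k-1))N}N^{O(1)}.$$
The saving in the exponent does not depend on $w$, so SETH is false.
\end{proof}

To prove Lemma~\ref{lem:reduction} we turn $\Pi$ into a folded hypergraph. There is one obstacle: a rule works in one direction only, whereas an edge can infect any of its nodes. An edge in which the premise appears twice would act in one direction. We obtain such edges by storing each pair in three copies, scaled by the three non-zero elements of $\F_4$. These add up to zero, as~\eqref{eq:additive} requires.

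Let $\F_4=\{0,1,\omega,\omega^2\}$, let $s=\lceil M/(2k-2)\rceil$, and let $Z=\F_4^s$, which we identify as an $\F_2$-space with $\F_2^{2s}$. Note that $|Z|\leq 4\cdot 2^{M/(k-1)}$. After adding bits that no rule uses, we may identify $\F_2^M$ with $Z^{k-1}$. For $x=(x_1,\dots,x_{k-1})\in Z^{k-1}$ we append a checksum and write
$$\hat x=(x_1,\dots,x_{k-1},\,x_1+\dots+x_{k-1})\in Z^k.$$
The map $x\mapsto\hat x$ is linear, and its image consists of the tuples whose entries add up to zero.

\begin{definition}[$\cH(\Pi)$]\label{def:HPi}
For each rule $\rho$ introduce three {\em private} symbols $\rho_1,\rho_2,\rho_3$. The states of $\cH(\Pi)$ are the pairs $(p,\theta)$, where $p$ is a state of $\Pi$ or a private symbol, and $\theta\in\F_4\setminus\{0\}$. Write $[p,\theta,z]$ for the node $((p,\theta),\theta z)$. For every rule $\rho=(q,A,q_1,\delta_1,q_2,\delta_2)$ and every $\theta\neq 0$ there are four links, with the following edges:
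\begin{align*}
&\{[q_m,\theta,z+\hat\delta_m],\ [\rho_m,\theta,z]\} &&\text{for } z\in Z^k \quad(\text{one link for each } m=1,2),\tag{L1}\\
&\{[\rho_1,\theta,z],\ [\rho_2,\omega\theta,z],\ [\rho_3,\omega^2\theta,z]\} &&\text{for } z\in A\times Z,\tag{L2}\\
&\{[\rho_3,\theta,z],\ [\rho_3,\omega\theta,z],\ [q,\omega^2\theta,z]\} &&\text{for } z\in Z^k.\tag{L3}
\end{align*}
For every $\theta\neq 0$ there is a {\em source} link with the single edge $\{[\acc,\theta,0]\}$. All these links have $\beta_c=0$. Finally there is a {\em target} link with $\beta_c=1$ and the single edge $\{v^*\}$, where $v^*=[\init,1,0]$.
\end{definition}

We begin with the size of $\cH(\Pi)$ and condition (i) of the Key Lemma.

\begin{proposition}\label{prop:simple}
The following hold.
\begin{itemize}
\item[(a)] $\cH(\Pi)$ is a folded hypergraph.
\item[(b)] $\Sigma(\cH(\Pi))$ has $O(|\Pi|\,|Z|)$ bags, each with at most $k+2$ variables.
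\item[(c)] Any two distinct links share at most one state.
\end{itemize}
\end{proposition}

\begin{proof}
In each of (L1)--(L3) the parameter $z$ ranges over a product of $k$ subsets of $Z$, because $A$ is a subcube, and row $i$ of the edge depends only on $z_i$. The entries in row $i$ add up to the $i$th entry of $\theta\hat\delta_m$ in (L1), and to $(1+\omega+\omega^2)\theta z_i=0$ in (L2) and (L3). So~\eqref{eq:additive} holds, and $|Y_{c,i}|\leq|Z|$. This gives (a) and (b).

Every link has at most one state that is not private. Hence two links with two common states have a common private state, and so come from the same rule. A link (L1) has its only private state in common with just one other link, of type (L2), and all states of that link are private. Distinct links (L2) of a rule are disjoint. A link (L2) meets a link (L3) only in its single state of the form $(\rho_3,\theta)$. Two distinct links (L3) of a rule share one state $(\rho_3,\theta)$ and nothing else. This proves (c).
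\end{proof}

Next we determine the infected nodes. Extend truth to the private symbols as follows. For $m=1,2$, the pair $(\rho_m,x)$ is true if $(q_m,x+\delta_m)$ is true. The pair $(\rho_3,x)$ is true if $x\in A$ and both $(\rho_1,x)$ and $(\rho_2,x)$ are true; in this case $(q,x)$ is true as well. Let
$$X_0=\{[p,\theta,\hat x]\mid (p,x)\text{ is true and }\theta\neq 0\}.$$

\begin{claim}[The process without the target]\label{cl:X0}
If the target link is removed, then the final set of infected nodes is $X_0$.
\end{claim}

\begin{proof}
The source links infect the three nodes of $(\acc,0)$. Suppose that $x\in A$ and that all three nodes of each of the pairs $(q_1,x+\delta_1)$ and $(q_2,x+\delta_2)$ are infected. Then (L1), (L2) and (L3) infect, in this order, all three nodes of $(\rho_1,x)$ and $(\rho_2,x)$, of $(\rho_3,x)$, and of $(q,x)$. By induction the nodes of all true pairs of $\Pi$ are infected, and hence so is all of $X_0$.

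It remains to check that $X_0$ is closed. An edge (L1)--(L3) whose parameter $z$ is not of the form $\hat x$ is disjoint from $X_0$, so let $z=\hat x$. An edge (L1) has both or neither of its nodes in $X_0$. For (L2) and (L3), if $(\rho_3,x)$ is true then the whole edge lies in $X_0$. If it is not true, then two nodes of (L3) are outside $X_0$. In that case $(\rho_1,x)$ or $(\rho_2,x)$ also fails for an edge (L2), since there $x\in A$, and again two nodes are outside $X_0$.
\end{proof}

\begin{claim}[The process with the target]\label{cl:X}
We have $X(\cH(\Pi))=X_0\cup\{v^*\}$. This set is consistent if and only if $\Pi$ does not accept.
\end{claim}

\begin{proof}
Suppose that $\Pi$ accepts. Then $v^*\in X_0$, so $X_0$ is closed for the target link too, and $X=X_0$. The nodes of $X_0$ can be infected through edges with $\beta_c=0$. By induction along this process, a witness of consistency must vanish on $X_0$. The target link requires $\val(v^*)=1$, so there is no witness.

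Suppose that $\Pi$ does not accept. As $\init$ is never a premise, every edge through $v^*$ other than the target has type (L3), with $q=\init$ and $z=0$. Its other two nodes lie outside $X_0$, since otherwise $(\init,0)$ would be true. Hence $X_0\cup\{v^*\}$ is closed, and the target is the only edge inside this set that contains $v^*$. The function that is $1$ at $v^*$ and $0$ on $X_0$ is a witness of consistency.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Condition (i) of the Key Lemma is Proposition~\ref{prop:simple}(c). By Claim~\ref{cl:X}, the $k$ entries of every infected node add up to zero. So any $k-1$ of them determine the last one, which gives condition (ii). By the Key Lemma and Claim~\ref{cl:X}, the system $\Sigma(\cH(\Pi))$ has a $k$-strategy if and only if $\Pi$ does not accept. Lemma~\ref{lem:CFI} and Proposition~\ref{prop:simple}(b) now give the graphs, and their construction shows that the number of edges is linear in their order.

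Each bag, with its variables and its equation, can be written down directly from a rule, a row, a scalar $\theta$ and an element of $Z$, in time $(M+|\Pi|)^{O(1)}$. Numbering the colours and the vertices and listing the edges then takes a bounded number of sorting passes, which a multitape Turing machine performs by merge sort within the stated time.
\end{proof}

\bigskip

\section{Proof of Theorem~\ref{thm:mainTM} (Turing Machines).}\label{sec:TM}

It is well known that $2^M$ steps of a Turing machine can be simulated by an alternating procedure with $O(M)$ bits of memory~\cite{CKS}. The usual proof stores a time and a tape position, and thus needs about $2M$ bits. This would halve our exponent. We avoid the loss by looking at a cell at distance about $2^m$ from the head only at times divisible by $2^m$. Then the $m$ lowest bits of the register are free to hold the position. The use of these scales is taken from the simulations of Hennie and Stearns~\cite{HS} and Pippenger and Fischer~\cite{PF}.

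\begin{lemma}\label{lem:simulation}
Let $\cM$ be a deterministic multitape Turing machine. Given $M$ and a word of length at most $M$, one can construct in time $M^{O(1)}$ a program on $M$ bits that accepts if and only if $\cM$ accepts the word in fewer than $2^M$ steps.
\end{lemma}

\begin{proof}
We assume that $\cM$ stays in its final configuration after halting. The cells of each tape are indexed by integers, all heads start at cell $0$, and the input starts at cell $0$ of the first tape. For a tape $a$, let $b_a(m,t)$ be the position of its head at time $t$, divided by $2^m$ and rounded down. Thus $b_a(0,t)$ is the position itself, and the parity of $b_a(m,t)$ is its $m$th binary digit. For $0\leq t<2^M$ we consider three kinds of questions.
\begin{itemize}
\item[(Q1)] What is the state of $\cM$ at time $t$?
\item[(Q2)] What is the parity of $b_a(m,t)$? Here $0\leq m\leq M+1$.
\item[(Q3)] Which symbol is in cell $x=(b_a(m,t)+j)2^m+r$ of tape $a$ at time $t$? Here $0\leq m\leq M$, the time $t$ is divisible by $2^m$, $|j|\leq 5$ and $0\leq r<2^m$.
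\end{itemize}
We describe a procedure, of the kind in the remark after Definition~\ref{def:program}, that verifies a claimed answer. The register holds $t$ for (Q1) and (Q2), and $t+r$ for (Q3). The other parameters and the claimed answer take $O(\log M)$ bits. To \textit{ask} a question means to guess its answer and to split off a branch that verifies the guess, using its own copy of the register.

If $t=0$, the answer is found directly from the register and the input. Let $t>0$. By asking (Q1) at time $t-1$, and (Q3) with $m=j=r=0$ at time $t-1$ for each tape, we learn the last step of $\cM$. This answers (Q1). To answer (Q2), we also ask for the binary digits $0,\dots,m$ of $b_a(0,t-1)$ one at a time, and add the last move of the head, remembering only the carry. For (Q3) there are three cases.

\emph{Case 1: $|j|\leq 2$ and $m=0$.} Learn the last step as above, and let $d\in\{-1,0,1\}$ be the move on tape $a$. Then $x=b_a(0,t-1)+j+d$. If $j+d=0$, the answer is the symbol just written. Otherwise it is the answer to (Q3) at time $t-1$, with $m=0$ and with $j+d$ in place of $j$.

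\emph{Case 2: $|j|\leq 2$ and $m\geq 1$.} Write $r=e2^{m-1}+r'$ with $e\in\{0,1\}$ and $0\leq r'<2^{m-1}$, and ask for the parity $p$ of $b_a(m-1,t)$. Then
$$x=(b_a(m-1,t)+j')2^{m-1}+r',\qquad\text{where } j'=2j+e-p.$$
Since $|j'|\leq 5$, this is a question (Q3) at the same time and at level $m-1$. Its register content is $t+r'$.

\emph{Case 3: $|j|\geq 3$.} We have $m<M$, since $0<t<2^M$. Let $t'$ be the largest multiple of $2^{m+1}$ that is smaller than $t$, so $t-t'\leq 2^{m+1}$. At time $t$ the cell $x$ is at distance more than $2^{m+1}$ from the head. Hence it is not visited between times $t'$ and $t$, and it holds the same symbol at both. The difference $\Delta=b_a(m,t)-b_a(m,t')$ satisfies $|\Delta|\leq 2$, so it is determined by the residues of these two numbers modulo $8$. We learn them by asking (Q2) at levels $m,m+1,m+2$ at both times. Let $p$ be the parity of $b_a(m,t')$, and write $p+\Delta+j=2j'+e$ with $e\in\{0,1\}$. Then $|j'|\leq 4$ and
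$$x=(b_a(m+1,t')+j')2^{m+1}+e2^m+r.$$
This is a question (Q3) at time $t'$ and level $m+1$. Its register content is $t'+e2^m+r$.

In all cases the new register content arises from the old one by clearing the lowest bits, subtracting a power of two, or setting a single bit. These operations are done in place with $O(\log M)$ extra bits. Questions (Q1) and (Q2) refer only to earlier times. A question (Q3) refers only to earlier times, to (Q2) at the same time, or to (Q3) at the same time and a lower level. So the recursion terminates, and by induction a claimed answer is accepted if and only if it is correct. The whole procedure sets the register to $2^M-1$ and verifies that the state at this time is accepting.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mainTM}]
We use the time hierarchy theorem of Hennie and Stearns~\cite{HS}: if $T_2$ is time-constructible and $T_1\log T_1=o(T_2)$, then some language is decided by a multitape Turing machine in time $O(T_2)$, and by none in time $O(T_1)$. Fix such a language $\mathcal L$ for $T_2(N)=2^N$ and $T_1(N)=2^N/N^2$. By Lemma~\ref{lem:simulation}, membership of a word of length $N$ in $\mathcal L$ is expressed by a program on $N+O(1)$ bits of size $O(N^a)$, where $a\geq 1$ is an absolute constant. Put $C=a+1$.

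Lemma~\ref{lem:reduction} turns this program into two graphs on at most $n_0=\Theta(N^a2^{N/(k-1)})$ vertices, in time $2^{N/(k-1)}N^{O(1)}\leq 2^{N/2}N^{O(1)}$. The word lies in $\mathcal L$ if and only if the graphs are not $k$-equivalent. A Turing machine with the running time in the theorem would therefore decide $\mathcal L$ in time
$$2^{N/2}N^{O(1)}+O\big(n_0^{k-1}/(\log n_0)^{Ck}\big)=O\big(2^NN^{a(k-1)-Ck}\big)=O(2^N/N^3),$$
which contradicts the choice of $\mathcal L$.

Finally, suppose that a deterministic random access machine decides $k$-equivalence in time $T=O(n^{(k-1)/2-\varepsilon})$. Our graphs have $O(n)$ edges. As in~\cite{CR}, a Turing machine can keep the used memory cells in a list and scan this list once per step. On these graphs it then runs in time $T(T+n)(\log n)^{O(1)}$. Since $(k-1)/2\geq 1$, this is at most $n^{k-1-\varepsilon}(\log n)^{O(1)}$, which we have just excluded.
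\end{proof}

\bigskip

\begin{thebibliography}{99}

\bibitem{AIK} A. Adachi, S. Iwata and T. Kasai, Some combinatorial game problems require $\Omega(n^k)$ time, \emph{J. ACM} 31 (1984), 361--376.

\bibitem{ABD} A. Atserias, A. Bulatov and A. Dawar, Affine systems of equations and counting infinitary logic, \emph{Theoret. Comput. Sci.} 410 (2009), 1666--1683.

\bibitem{Babai} L. Babai, Graph isomorphism in quasipolynomial time, \emph{Proc. 48th ACM Symposium on Theory of Computing} (2016), 684--697.

\bibitem{BKPS} J. Balogh, G. Kronenberg, A. Pokrovskiy and T. Szab\'o, The maximum length of $K_r$-bootstrap percolation, arXiv:1907.04559 (2019).

\bibitem{Berkholz} C. Berkholz, Lower bounds for existential pebble games and $k$-consistency tests, \emph{Log. Methods Comput. Sci.} 9(4) (2013).

\bibitem{CFI} J.-Y. Cai, M. F\"urer and N. Immerman, An optimal lower bound on the number of variables for graph identification, \emph{Combinatorica} 12 (1992), 389--410.

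\bibitem{CKS} A. K. Chandra, D. C. Kozen and L. J. Stockmeyer, Alternation, \emph{J. ACM} 28 (1981), 114--133.

\bibitem{CR} S. A. Cook and R. A. Reckhow, Time bounded random access machines, \emph{J. Comput. System Sci.} 7 (1973), 354--375.

\bibitem{DN} S. D\"oring and D. Neuen, The classical Weisfeiler--Leman algorithm stabilizes in $O(n)$ rounds, arXiv:2609.17364 (2026).

\bibitem{Dvorak} Z. Dvo\v{r}\'ak, On recognizing graphs by numbers of homomorphisms, \emph{J. Graph Theory} 64 (2010), 330--342.

\bibitem{Furer} M. F\"urer, Weisfeiler--Lehman refinement requires at least a linear number of iterations, \emph{Proc. 28th International Colloquium on Automata, Languages and Programming} (2001), 322--333.

\bibitem{Grohe} M. Grohe, Equivalence in finite-variable logics is complete for polynomial time, \emph{Combinatorica} 19 (1999), 507--532.

\bibitem{GLNS} M. Grohe, M. Lichter, D. Neuen and P. Schweitzer, Compressing CFI graphs and lower bounds for the Weisfeiler--Leman refinements, \emph{Proc. 64th IEEE Symposium on Foundations of Computer Science} (2023).

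\bibitem{Hella} L. Hella, Logical hierarchies in PTIME, \emph{Inform. and Comput.} 129 (1996), 1--19.

\bibitem{HS} F. C. Hennie and R. E. Stearns, Two-tape simulation of multitape Turing machines, \emph{J. ACM} 13 (1966), 533--546.

\bibitem{IL} N. Immerman and E. Lander, Describing graphs: a first-order approach to graph canonization, in \emph{Complexity Theory Retrospective}, Springer (1990), 59--81.

\bibitem{IP} R. Impagliazzo and R. Paturi, On the complexity of $k$-SAT, \emph{J. Comput. System Sci.} 62 (2001), 367--375.

\bibitem{OpenAI} OpenAI, Unconditional time lower bounds for Weisfeiler--Leman equivalence, preprint, \texttt{github.com/openai/math} (September 2026).

\bibitem{PF} N. Pippenger and M. J. Fischer, Relations among complexity measures, \emph{J. ACM} 26 (1979), 361--381.

\bibitem{WL} B. Weisfeiler and A. Leman, The reduction of a graph to canonical form and the algebra which appears therein, \emph{Nauchno-Technicheskaya Informatsia, Ser. 2}, no. 9 (1968), 12--16.

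\end{thebibliography}

\end{document}
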